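\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\bg}{\mathbf{g}}
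\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Carleson operators along real-analytic submanifolds]{On Carleson operators of Radon-type along real-analytic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximally modulated and maximally truncated singular Radon transform along a real-analytic submanifold, of any dimension and codimension, is bounded on $L^p$ for all $1<p<\infty$. The phases may range over any finite-dimensional space of real-analytic functions, and in particular over all polynomials of bounded degree. We also obtain distributional estimates of Hunt type. Analyticity cannot be weakened to smoothness: every non-degenerate quadratic hypersurface has a smooth perturbation along which the operator with linear phases is unbounded on every $L^p$. Thus Stein's question on Carleson operators along submanifolds of finite type has a positive answer in the analytic category and a negative answer in the smooth category.
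\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singular integrals along a submanifold, in which the kernel is multiplied by an oscillating factor that may be chosen anew at every point. Fix integers $n,m\geq1$ and let $T_0=[-1,1]^n$. Given a map $\ga:T_0\to\R^m$, a Calder\'on-Zygmund kernel $K$ on $\R^n$ (see \S\ref{sec_conv}), and a class $\Pcal$ of real-valued phases, define
\beq\label{C_dfn}
\Ccal f(x)=\sup_{P\in\Pcal}\ \sup_{0<r<R\leq1}\Big|\int_{r<|y|<R}f(x-\ga(y))e^{iP(y)}K(y)\,dy\Big|.
\eeq
Stein asked whether operators of this kind are bounded on $L^p$ when $\ga$ parametrizes a submanifold of finite type and $\Pcal$ is, for instance, the space $\Pcal_d$ of all real polynomials of degree at most $d$; see \cite[\S1.1]{AMPY24}. Our main result answers this whenever $\ga$ is real-analytic. It requires no curvature of $\ga$, and no independence between $\ga$ and the phases.

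\begin{thm}\label{thm_main}
Let $\ga$ be non-constant and real-analytic on a neighborhood of $T_0$. Let $\Pcal$ be a finite-dimensional space of real-valued functions that are real-analytic on a neighborhood of $T_0$. Then for every $1<p<\infty$ there is a constant $A$ such that
\[
\|\Ccal f\|_{L^p(\R^m)}\leq A\|f\|_{L^p(\R^m)}.
\]
Moreover, there are $c,C>0$ such that whenever $|f|\leq\one_F$ for a set $F$ of finite measure,
\beq\label{Hunt}
|\{\Ccal f>\lam\}|\leq C|F|\cdot
\begin{cases}\lam^{-1}\log^C(2/\lam),&0<\lam\leq1,\\ \exp(-\lam^c),&\lam\geq1.\end{cases}
\eeq
The constants depend only on $\ga$, $\Pcal$, the Calder\'on-Zygmund constants of $K$, and (for $A$) on $p$.
\end{thm}

Theorem \ref{thm_main} applies, for example, to spherical caps, to all analytic plane curves, and to helices. If the components of $\ga$ are homogeneous polynomials and $\Pcal=\Pcal_d$, then a dilation turns the restriction $R\leq1$ into $R\leq2^k$ without changing the constants. Monotone convergence then gives the following.

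\begin{cor}\label{cor_quadric}
Let $n\geq1$, let $Q$ be any quadratic form on $\R^n$, and let $\ga(y)=(y,Q(y))$ and $\Pcal=\Pcal_d$. The conclusions of Theorem \ref{thm_main} hold with the supremum in \eqref{C_dfn} taken over all $0<r<R<\infty$.
\end{cor}

This contains the main theorem of Anderson, Maldague, Pierce and Yung \cite{AMPY24}. That theorem assumes that $n\geq2$, that $Q$ is non-degenerate, and that the phases lie in the span of fixed homogeneous polynomials $p_2,\ldots,p_d$ with $\deg p_j=j$ and $p_2$ not a nonzero multiple of $Q$.

For smooth submanifolds the answer to Stein's question is negative, even for hypersurfaces of non-vanishing Gaussian curvature and for linear phases.

\begin{thm}\label{thm_smooth}
Let $n\geq1$ and let $Q$ be a non-degenerate quadratic form on $\R^n$. There is a function $h\in C^\infty(\R^n)$, of arbitrarily small $C^2$ norm and vanishing to infinite order at the origin, such that for $\ga(y)=(y,Q(y)+h(y))$ the operator
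\[
f\mapsto\sup_{\xi\in\R^n}\Big|\mathrm{p.v.}\int_{|y|<1}f(x-\ga(y))e^{i\xi\cdot y}\frac{y_1}{|y|^{n+1}}\,dy\Big|
\]
satisfies no \emph{a priori} bound on $L^p(\R^{n+1})$, for any $1\leq p\leq\infty$.
\end{thm}

\subsection{Relation to previous work}
When $\ga(y)=y$ and the phases are linear, \eqref{C_dfn} is the operator of Carleson \cite{Car66}, Hunt \cite{Hun68} and Sj\"olin \cite{Sjo71}; a second proof of its boundedness is due to Fefferman \cite{Fef73}. Polynomial phases without linear terms were treated by Stein and Wainger \cite{SW01}, and all polynomial phases by Lie \cite{Lie20} and Zorin-Kranich \cite{ZK21}.

The study of the Radon-type problem began with the work of Pierce and Yung on the paraboloid \cite{PY19}, which was extended to non-degenerate quadratic hypersurfaces in \cite{AMPY24}. In the plane, after partial results in \cite{GPRY17}, Beltran, Guo and Hickman \cite{BGH24} treated cubic monomial phases along the parabola, and Hsu and Lie \cite{HL24} treated non-resonant monomial phases along monomial curves. Further recent results for the paraboloid appear in \cite{Zha26,Zhu26}.

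The difficulty of the problem is governed by the modulations $f\mapsto e^{iq}f$ that leave $\Ccal f$ unchanged. Becker \cite{Bec23} first bounded an operator along the paraboloid having such a symmetry with $q$ linear, for $n\geq2$ and a restricted range of $p$. The closest earlier result is that of Hsu and Lie \cite{HL26}. It covers all $n\geq1$ and $1<p<\infty$, for the phases $a\cdot(y,|y|^2)$ with $a$ orthogonal to a fixed nonzero vector of $\R^n\times\{0\}$. This restriction excludes the quadratic symmetry $q(x)=x_1^2+\cdots+x_n^2+x_{n+1}$ discussed in \cite{Bec23}. The cases with symmetries of higher degree, including linear phases along the parabola, are left open in \cite{HL26}; they are covered by Corollary \ref{cor_quadric}.

Along an analytic submanifold the symmetries need not be polynomial. For $\ga(y)=(y,\log(2+y))$ and linear phases, every multiple of $q(x)=e^{-x_2}$ is a symmetry. Moreover, since the phases are arbitrarily large, one cannot simply replace $\ga$ by a Taylor polynomial; Theorem \ref{thm_smooth} shows that no such argument can succeed. In the unmodulated setting, the fact that analyticity can take the place of curvature is known from the work of Stein and Street \cite{SS12}.

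\subsection{Overview of the argument}
The proof of Theorem \ref{thm_main} has five steps. Each of the first four reduces the problem to the statement that opens the next.

{\bf Step 1} (\S\ref{sec_step1}) sorts the scales at each point by the size of their contribution, as in the arguments of Carleson and Hunt. We assume that the phases making a large contribution can be approximated from a short list. Each phase on the list gives an unmodulated singular Radon transform, for which we prove an estimate of John-Nirenberg type.

{\bf Step 2} (\S\ref{sec_step2}) constructs the list, using a notion of density in the spirit of Fefferman. The input is an inverse theorem at a single scale (Theorem \ref{thm_inverse}): if a modulated average along $\ga$ is not small, then its phases often come from a modulation $e^{iq}$, with $q$ in a fixed finite-dimensional space.

{\bf Step 3} (\S\ref{sec_step3}) reduces the inverse theorem to a local statement for the moment map. We use the Nullstellensatz to show that a local approximate symmetry is close to an exact one, and then induct on the size of the phases. This is where the non-polynomial symmetries appear.

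{\bf Step 4} (\S\ref{sec_step4}) controls modulated averages along the moment map by a Gowers norm on small boxes. The point is that taking a difference decreases the size of the phases. The subsequent passage to a dual function is an idea familiar from the work of Peluse and Prendiville \cite{PP24}.

{\bf Step 5} (\S\ref{sec_step5}) applies the quasipolynomial inverse theorem for the Gowers norms of Leng, Sah and Sawhney \cite{LSS24}, and the equidistribution theorem of Leng \cite{Len23}, to obtain a polynomial phase. These two theorems are the deep external inputs to the paper. No form of Carleson's theorem is assumed.

Theorem \ref{thm_smooth} is proved in \S\ref{sec_smooth}. We do not treat Radon transforms that fail to be translation invariant, and we do not claim that the exponents $c,C$ in \eqref{Hunt} are sharp.

\section{Preliminaries}\label{sec_prelim}

\subsection{Conventions}\label{sec_conv}
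We write $A\ll B$ for $A\leq CB$, and $A\approx B$ if also $B\ll A$. The positive constants $c,C$ may change from line to line. For $0<\del\leq1/2$, the symbol $Z_\del$ denotes a quantity of the form
\[
Z_\del=\exp(C\log^C(2/\del)),
\]
again with changing $C$. Note that $Z_{1/Z_\del}$ has the same form. Operator norms are taken on $L^2$. Cubes have sides parallel to the axes, and $r_T$ is half the side length of the cube $T$. We set $T_k=[-2^k,2^k]^n$, and write $\|v\|_T=\sup_Tv-\inf_Tv$.

A Calder\'on-Zygmund kernel is a tempered distribution $K$ with $\hat K\in L^\infty$ that agrees away from the origin with a $C^1$ function satisfying $|\partial^\alpha K(y)|\ll|y|^{-n-|\alpha|}$ for $|\alpha|\leq1$. By \cite[\S5]{SW01}, away from the origin $K=\sum_kK_k$, where $K_k(y)=2^{-nk}\phi_k(2^{-k}y)$. The $\phi_k$ are supported in $1/4\leq|y|\leq1$, have integral zero, and are uniformly bounded in $C^1$. We normalize so that $\|K_k\|_1\leq1$.

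We may assume that $\ga(0)=0$ and that $P(0)=0$ for $P\in\Pcal$. By Fubini's theorem we may replace $\R^m$ by the span of $\ga(T_0)$, so the components of $\ga$ are linearly independent. For a function $q$ on $\R^m$ we define
\[
q|_x(y)=q(x-\ga(y))-q(x).
\]
Conjugating an operator with phase $P$ by the modulation $e^{iq}$ changes the phase at the point $x$ to $P-q|_x$. If $q$ ranges over a finite-dimensional translation invariant space and $x$ ranges over $\R^m$, the functions $q|_x$ span a finite-dimensional space.

\subsection{Spaces of analytic functions}

\begin{lemma}\label{lemma_an}
Let $v$ range over a finite-dimensional space of real-valued real-analytic functions on a neighborhood of $T_0$. For every sufficiently large $N$, all cubes $T'\subset T\subset T_0$, and all $y\in T$:
\begin{enumerate}[label=(\alph*)]
\item $\|v\|_T\approx\sum_{1\leq|\beta|\leq N}r_T^{|\beta|}|\partial^\beta v(y)|$;
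\item $(r_{T'}/r_T)^N\|v\|_T\ll\|v\|_{T'}\ll(r_{T'}/r_T)\|v\|_T$;
\item $|\avg_Te^{iv}\phi|\ll\|v\|_T^{-c}$ if $|\phi|+r_T|\nabla\phi|\leq1$;
\item $|\{y'\in T:|v(y')|\leq\ep\sup_T|v|\}|\ll\ep^c|T|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By analyticity and compactness, for large $N$ we have $\sum_{1\leq|\beta|\leq N}|\partial^\beta v(y)|\approx\|v\|_{T_0}$, uniformly in $y\in T_0$. On $T$, the remainder after the Taylor polynomial of degree $N$ at $y$ is $O(r_T^{N+1}\|v\|_{T_0})$. This is at most $O(r_T)$ times the right side of (a), which proves (a) for small $r_T$. For $r_T\approx1$ we compare $T$ with a small subcube and with $T_0$. Part (b) follows from (a).

By (a), after we rescale $T$ to $T_0$, the function $v/\|v\|_T$ has bounded derivatives of positive order, and at every point some derivative of order between $1$ and $N$ is $\gg1$. Parts (c) and (d) are therefore the standard van der Corput and sublevel set estimates; see \cite[Ch.~VIII \S2.2]{Ste93} and \cite{CCW99}.
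\end{proof}

The same proof applies to boxes in $\R^m$ with sides $\approx r^{a_1},\ldots,r^{a_m}$, where $r\ll1$ and the $a_j$ are positive integers, if $|\beta|$ is replaced by $\sum a_j\beta_j$. For a translation invariant space the constants do not depend on the position of the box.

\subsection{Averages over one cube}
For a cube $T\subset T_0$, the map $\xi\mapsto\|\xi\cdot\ga\|_T$ is a norm on $\R^m$. Choose an invertible matrix $L_T$ with $\|\xi\cdot\ga\|_T\approx|L_T^t\xi|$. A \emph{$T$-cell} is a translate of $L_T([0,1]^m)$. The set $\ga(T)$ is covered by $O(1)$ such cells. By Lemma \ref{lemma_an}(b), a $T$-cell has diameter $\ll r_T$ and contains a cube of side $\gg r_T^N$.

\begin{lemma}\label{lemma_avg}
Let $Bf(x)=\avg_{y\in T}f(x-\ga(y))b_x(y)$, where $b$ is measurable and $|b|\leq1$.
\begin{enumerate}[label=(\roman*)]
\item $\|\one_EB\|+\|B\one_E\|\ll\sup_\Pi(|E\cap\Pi|/|\Pi|)^c$, the supremum being over $T$-cells.
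\item If $\|\one_EB\|\geq\del$, there are a $T$-cell $\Pi$ and $|g|\leq\one_{E\cap\Pi}$ with $\|B^*g\|_2^2\gg\del^C|\Pi|$.
\end{enumerate}
Suppose also that $r_T|\nabla_yb_x|\leq\Lam$, where $\Lam\geq1$.
\begin{enumerate}[label=(\roman*),start=3]
\item If $H\geq1$ and $\hat f(\xi)=0$ for $|L_T^t\xi|\leq H\Lam$, then $\|Bf\|_2\ll H^{-c}\|f\|_2$.
\item Let $\E$ be the conditional expectation for a tiling by translates of a parallelepiped whose image under $L_T^{-1}$ has diameter at most $\rho$. Then $\|B(1-\E)\|\ll(\rho\Lam)^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a linear change of variables, $L_T$ is the identity. For $b=1$ the multiplier of $B$ is $O(|\xi|^{-c})$ by Lemma \ref{lemma_an}(c). Sobolev embedding and pointwise domination show that, for general $b$, both $B$ and $B^*$ map $L^2$ to $L^p$ for some $p>2$. Since these operators are local at unit scale, H\"older's inequality gives (i).

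For (ii), locality gives a cell with $\|\one_{E\cap\Pi}B\|\gg\del$. Take a unit vector $g$ that nearly attains the norm of the adjoint. By (i) we may discard the part of $g$ where $|g|>\del^{-C}$, and we then multiply by $\del^C$.

For (iii), split $T$ into cubes $T'$ with $r_{T'}\approx r_T/(H^{1/2}\Lam)$. Freezing $b_x$ on each $T'$ causes an error $O(H^{-1/2})$ in norm. By Cauchy-Schwarz and Plancherel, it remains to bound $\avg_{T'}|\avg_{y\in T'}e^{-i\xi\cdot\ga(y)}|^2$ for $|\xi|\geq H\Lam$. By Lemma \ref{lemma_an}(d), $r_T|\nabla(\xi\cdot\ga)|\geq H^{3/4}\Lam$ outside a proportion $O(H^{-c})$ of $T$. Thus $\|\xi\cdot\ga\|_{T'}\gg H^{1/4}$ for all but a proportion $O(H^{-c})$ of the $T'$, and Lemma \ref{lemma_an}(c) applies.

Finally, by the Poincar\'e inequality, $1-\E$ has norm $O(\rho H\Lam)$ on functions with frequencies $|\xi|\leq H\Lam$. Part (iv) follows from (iii) with $H=(\rho\Lam)^{-1/2}$.
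\end{proof}

\subsection{Singular and maximal Radon transforms}
After a linear change of variables in $\R^m$, the lowest order homogeneous terms of $\ga_1,\ldots,\ga_m$ at the origin are linearly independent. Let their degrees be $a_1,\ldots,a_m$. For $k\leq0$ we may then take $L_{T_k}=\mathrm{diag}(2^{a_jk})$.

For $k\in\Z$ let $\Dcal_k$ be the dyadic grid of boxes with sides $2^{a_1k},\ldots,2^{a_mk}$. Write $k(I)=k$ for $I\in\Dcal_k$, and let $I_k(x)\in\Dcal_k$ be the box containing $x$. Let $I^*$ be the concentric dilate of $I$ by a fixed large odd integer, so that $I\pm\ga(T_{k(I)})\subset I^*$ if $k(I)\leq0$. Let $\E_k$ be the conditional expectation for $\Dcal_k$, and $\D_k=\E_{k-1}-\E_k$. For $k\leq0$ put $R_ku(x)=\int u(x-\ga(y))K_k(y)dy$, and define
\[
\Mcal u(x)=\sup_{k\leq0}\avg_{y\in T_k}|u(x-\ga(y))|,\qquad Mu(x)=\sup_{k\leq0}\avg_{I_k(x)^*}|u|,\qquad [h_k]^*=\sup_\sig\Big|\sum_{k\in\sig}h_k\Big|.
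\]
Here and below $\sig$ denotes a finite interval of non-positive integers. The operator $M$ is of weak type $(1,1)$, and $\Mcal$ is bounded on $L^2$ \cite[Ch.~XI]{Ste93}. The next lemma is a martingale form of standard estimates; compare \cite{DR86}.

\begin{lemma}\label{lemma_R}
\begin{enumerate}[label=(\roman*)]
\item $\|[R_kh_k]^*\|_2\ll(\sum_k\|h_k\|_2^2)^{1/2}$. The right side may be multiplied by $2^{-c|s|}$ if $h_k=\D_{k+s}h_k$ for all $k$, or if $s<0$ and $\E_{k+s}h_k=0$ for all $k$.
\item $\|[R_ku]^*\|_2\ll\|u\|_2$, and $\|[(1-\E_{k-L})R_ku]^*\|_2\ll2^{-cL}\|u\|_2$ for $L\geq0$.
\item If $|u|\leq1$ and $\lam>0$, then $|\{\Mcal u+[R_ku]^*>\lam\}|\ll\lam^{-1}\log(2+1/\lam)\|u\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|R_k\D_{k+s}\|+\|\D_{k+s}R_k\|\ll2^{-c|s|}$. For $s\leq0$ this follows from Lemma \ref{lemma_avg}(iv), applied to $\pm\ga$. For $s>0$ it holds because $\int K_k=0$, so that $R_k\D_{k+s}u$ vanishes outside boundary layers occupying a proportion $O(2^{-s})$ of the boxes in $\Dcal_{k+s-1}$. Now expand $R_kh_k=\sum_{s'}\D_{k+s'}R_kh_k$ and apply Doob's inequality for each $s'$. This gives (i), the improvements coming from a geometric mean of the two available bounds. Expanding also $u=\sum_s\D_{k+s}u$ gives (ii).

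In (iii) we may assume $\lam<1$. Take the Calder\'on-Zygmund decomposition $u=g+\sum_lb_l$ at height $c\lam$, where $b_l$ collects the stopping boxes of scale $l$. The $L^2$ bound handles $g$. Outside the enlarged stopping boxes, only the terms $R_kb_{k-s}$ with $s\geq1$ remain. Those with $s\leq C\log(2/\lam)$ have total $L^1$ norm $\ll\log(2/\lam)\|u\|_1$. By (i) the others have $L^2$ norm $\ll\lam\|u\|_1^{1/2}$, since $\sum_l\|b_l\|_2^2\ll\|u\|_1$. The same argument applies to $\Mcal$, with the supremum over $k$ bounded by an $\ell^2$ sum in the last step.
\end{proof}

\section{Step 1: Reduction to a short list of phases}\label{sec_step1}

The inequality \eqref{Hunt} gives restricted weak type $(p,p)$ for every $1<p<\infty$. By Marcinkiewicz interpolation it is therefore enough to prove \eqref{Hunt}. Fix $|f|\leq\one_F$.

A truncated integral in \eqref{C_dfn} differs from a sum of dyadic pieces by $O(\Mcal f)$. By continuity in $P$ and monotone convergence, it suffices to prove \eqref{Hunt} for $[A_kf]^*$, where
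\[
A_kf(x)=\int f(x-\ga(y))e^{iP_x(y)}K_k(y)\,dy,\qquad k_{\min}\leq k\leq0.
\]
Here $x\mapsto P_x\in\Pcal$ is measurable with finite range, and the bounds must not depend on this map or on $k_{\min}$. We abbreviate $\|\cdot\|_{T_k}$ to $\|\cdot\|_k$.

Let $\Qcal$ be a finite-dimensional translation invariant space of real-valued real-analytic functions on $\R^m$. For $\eta=2^{-\ell}$ with $\ell\geq0$ an integer, the \emph{$\eta$-window} of $(x,k)$ consists of the dyadic boxes $J$ that meet $I_k(x)^*$ and satisfy $k(J)\leq0$ and $|k(J)-k|\leq\ell$. We say that the scale $k$ is \emph{$\eta$-large} at $x$ if one of the following holds:
\begin{enumerate}[label=(\Alph*)]
\item $|A_kf(x)|>\eta$;
\item $|\avg_Je^{iq}f|>\eta$ for some $J$ in the $\eta$-window of $(x,k)$ and some $q\in\Qcal$ with $\|P_x-q|_x\|_k<1$.
\end{enumerate}
Let $k_\eta(x)$ be the greatest $\eta$-large scale at $x$, or $-\infty$ if there is none. Then $k_1=-\infty$ and $k_{2\eta}\leq k_\eta$.

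\begin{thm}\label{thm_list}
The space $\Qcal$ can be chosen, depending only on $\ga$ and $\Pcal$, so that the following holds for all $\eta=2^{-\ell}$ and $0<\theta\leq\eta\leq1/2$. There are a set $X$ and a finite list $\Lcal$ of pairs $(I,q)$, with $I$ dyadic, $k(I)\leq0$ and $q\in\Qcal$, such that
\[
|X|\ll\theta|F|,\qquad\sum_{(I,q)\in\Lcal}|I|\leq Z_\theta|F|.
\]
If $x\notin X$ and $k=k_\eta(x)>-\infty$, then some $(I,q)\in\Lcal$ satisfies $x\in I$, $k\leq k(I)$ and $\|P_x-q|_x\|_k\leq Z_\theta$.
\end{thm}

In this section we deduce \eqref{Hunt} from Theorem \ref{thm_list}.

\subsection{An estimate for one phase}

\begin{lemma}\label{lemma_tree}
Let $|u|\leq1$, let $I$ be dyadic with $k(I)\leq0$, let $\eta=2^{-\ell}$, and let $L\geq C\log(2/\eta)$ be an integer. For $x\in I$ outside a set of measure $\ll2^{-cL}|I|$, every interval $\sig\subset[k_{\min},k(I)]$ has the following properties.
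\begin{enumerate}[label=(\roman*)]
\item If for all $k\in\sig$ we have $|R_ku(x)|\leq2\eta$, and $|\avg_Ju|\leq\eta$ for every $J$ in the $\eta$-window of $(x,k)$, then $|\sum_{k\in\sig}R_ku(x)|\ll L^2\eta^c$.
\item If $\Mcal u(x)+Mu(x)\leq\eta$, then $|\sum_{k\in\sig}R_ku(x)|\ll L^2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y_k=\E_{k-L}R_ku$. On a dyadic box $J\subset I$, the scales $k\leq k(J)$ involve only $u\one_{J^*}$. By Lemma \ref{lemma_R}(ii), their sums satisfy
\beq\label{Y_err}
[R_ku-Y_k]^*\leq\eta\quad\text{on $J$, outside a set of measure $\ll2^{-cL}|J|$.}
\eeq
Let $G_k$ be the set where $|Y_k|\leq C\eta$ and, in addition, the following holds. In case (i), we require the stated condition on the $\eta$-window of $(x,k)$. In case (ii), we require $\avg_{I_l(x)^*}|u|\leq\eta$ for all $k\leq l\leq0$. Both $Y_k$ and $\one_{G_k}$ are constant on the boxes of $\Dcal_{k-L}$.

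Call $\sig$ admissible at $x$ if $x\in G_k$ for all $k\in\sig$. Let $S_l(x)$ be the supremum of $|\sum_{k\in\sig}Y_k(x)|$ over admissible $\sig\subset[k_{\min},l]$. Set $\kappa=CL\eta^c$ in case (i) and $\kappa=CL\eta$ in case (ii). By \eqref{Y_err} with $J=I$, it suffices to prove
\beq\label{JN}
|\{x\in I:S_{k(I)}(x)>2L\kappa\}|\leq2^{-L}|I|.
\eeq
We first prove the weaker statement that for every dyadic $J\subset I$,
\beq\label{half}
|\{x\in J:S_{k(J)}(x)>\kappa\}|\leq|J|/2.
\eeq
In case (ii), either $S_{k(J)}=0$ on $J$, or $\avg_{J^*}|u|\leq\eta$. In the latter event \eqref{half} follows from \eqref{Y_err} and Lemma \ref{lemma_R}(iii), applied to $u\one_{J^*}$.

In case (i), the top $\ell$ scales contribute $O(\ell\eta)$. For the others the windows lie in $J^*$, so we may assume that $u$ is supported in $J^*$. Let $d_l$ equal $\D_lu$ where $|\E_lu|\leq\eta$ and $|\E_{l-1}u|\leq\eta$, and let $d_l=0$ elsewhere. The function $\Psi(z)=\eta(\eta^2+|z|^2)^{1/2}-\eta^2$ is convex on $\C$, satisfies $0\leq\Psi(z)\leq\eta|z|$, and has Hessian $\gg1$ on the disc $|z|\leq\eta$. Hence
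\[
\|d_l\|_2^2\ll\int\Psi(\E_{l-1}u)-\int\Psi(\E_lu),\qquad\text{and so}\qquad\sum_l\|d_l\|_2^2\ll\eta|J|.
\]
Expand $R_ku=\sum_sR_k\D_{k+s}u$. If $x\in G_k$ and $|s|<\ell$, then $R_k\D_{k+s}u(x)=R_kd_{k+s}(x)$. By Lemma \ref{lemma_R}(i), the supremum of $|\sum_{k\in\sig}R_ku|$ over the remaining admissible intervals therefore has $L^2(J)$ norm $\ll(\ell\eta^{1/2}+2^{-c\ell})|J|^{1/2}$. Together with \eqref{Y_err}, this proves \eqref{half}.

Now let $\Omega_\lam=\{x\in I:S_{k(I)}(x)>\lam\}$, for $\lam\geq0$. For $x\in\Omega_\lam$, let $a$ be the largest left endpoint of an admissible interval whose sum exceeds $\lam$ in modulus. Then $J=I_{a-L}(x)$ lies in $\Omega_\lam$, and $a$ is constant on $J$. These boxes therefore partition $\Omega_\lam$. On $J$, split an admissible interval into its parts in $(a,0]$, in $(a-L,a]$, and in $(-\infty,a-L]$. This gives $S_{k(I)}\leq\lam+\kappa+S_{k(J)}$. By \eqref{half}, $|\Omega_{\lam+2\kappa}|\leq|\Omega_\lam|/2$, and \eqref{JN} follows by iteration.
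\end{proof}

\subsection{Summing over the sizes}
Fix a dyadic number $\beta\leq1$. For each dyadic $\eta\leq1/2$, apply Theorem \ref{thm_list} with $\theta=\eta\beta$, and take an integer $L\approx C\log Z_\theta$ with $C$ large. For every $(I,q)\in\Lcal$ apply Lemma \ref{lemma_tree} to $u=e^{iq}f$, using (i) with parameter $2\eta$ and (ii) with parameter $\beta$. The exceptional sets for this $\eta$ have total measure $\ll\theta|F|$. Summing in $\eta$, we discard a set of measure $\ll\beta|F|$.

Let $x$ lie outside this set. The scales at which $A_kf(x)\neq0$ are covered by the intervals $(k_{2\eta}(x),k_\eta(x)]$. Consider a subinterval $\sig$ of one of them, and let $(I,q)$ be the pair given by Theorem \ref{thm_list}. No scale in $\sig$ is $2\eta$-large. Thus the scales $k>k_\eta(x)-L$ in $\sig$ contribute $\ll L\min(\eta,\Mcal f(x))$.

For the remaining scales, Lemma \ref{lemma_an}(b) gives
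\[
\sum_k|A_kf(x)-e^{-iq(x)}R_k(e^{iq}f)(x)|\leq\sum_k\|P_x-q|_x\|_k\ll Z_\theta2^{-L},
\]
and these sums are at most $\theta$ by the choice of $L$. Since (A) and (B) both fail for $2\eta$, the hypothesis of Lemma \ref{lemma_tree}(i) holds on the remaining scales. Consequently
\[
[A_kf]^*(x)\ll\sum_\eta\eta^c\log^C(2/\eta\beta)\ll\log^C(2/\beta).
\]
If moreover $\Mcal f(x)+Mf(x)\leq\beta$, we may also use Lemma \ref{lemma_tree}(ii), and obtain
\[
[A_kf]^*(x)\ll\sum_\eta\min(\eta^c,\beta)\log^C(2/\eta\beta)\ll\beta\log^C(2/\beta).
\]
By Lemma \ref{lemma_R}(iii), the additional condition fails on a set of measure $\ll\beta^{-1}\log(2/\beta)|F|$. The first bound gives \eqref{Hunt} for large $\lam$, and the second gives it for the remaining $\lam$.

\section{Step 2: Reduction to an inverse theorem at a single scale}\label{sec_step2}

For a cube $T\subset T_0$ and a bounded measurable map $x\mapsto P_x\in\Pcal$, define
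\[
A_Tf(x)=\avg_{y\in T}f(x-\ga(y))e^{iP_x(y)}.
\]

\begin{thm}\label{thm_inverse}
There is a finite-dimensional translation invariant space $\Qcal$ of real-valued real-analytic functions on $\R^m$ with the following property. If $\|\one_EA_T\|\geq\del$, then there are $q\in\Qcal$ and a $T$-cell $\Pi$ such that
\beq\label{inv_concl}
|\{x\in E\cap\Pi:\|P_x-q|_x\|_T\leq Z_\del\}|\geq|\Pi|/Z_\del.
\eeq
The constants depend only on $\ga$ and $\Pcal$.
\end{thm}

We now deduce Theorem \ref{thm_list}, with the same $\Qcal$. We treat separately the points at which the scale $k(x):=k_\eta(x)$ satisfies (A), and those at which it satisfies (B).

\subsection{Points of type (A)}
Put $H_j=\exp(Cj^C)$ for $j\geq1$, with $C$ large. We will use Theorem \ref{thm_inverse} in the following form, for $E\subset I\in\Dcal_k$:
\beq\label{inv_k}
\|\one_EA_k\|>2^{-j}\ \Longrightarrow\ \|P_x-q|_x\|_k\leq H_j\text{ on a subset of $E$ of measure $\geq|I|/H_j$, for some $q\in\Qcal$.}
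\eeq
To see this, cut $T_k$ into cubes $T$ with $r_T\approx c2^{k-j}$, and freeze $K_k$ on each. One of them has $\|\one_EA_T\|\gg2^{-j}$. Apply Theorem \ref{thm_inverse}, and pass from $T$ to $T_k$ by Lemma \ref{lemma_an}(b).

The set of points of type (A) has measure $\ll\eta^{-2}|F|$, because $\Mcal f\gg\eta$ there. Let $j_0\approx C\log(2/\theta)$ and $H=H_{j_0}$. Start with $X$ equal to this set. As long as some pair $(I,q)$ with $k(I)\leq0$ violates
\beq\label{low_dens}
|\{x\in X\cap I:k(x)\leq k(I),\ \|P_x-q|_x\|_{k(x)}\leq H\}|<|I|/H,
\eeq
add that pair to $\Lcal$ and remove the set in \eqref{low_dens} from $X$. The process ends, since $k(x)\geq k_{\min}$. The selected boxes have total measure $\ll H\eta^{-2}|F|$, and the removed points satisfy the conclusion of Theorem \ref{thm_list}. It remains to bound the measure of the final set $X$, which satisfies \eqref{low_dens} for all pairs.

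Let $X_k=\{x\in X:k(x)=k\}$. For $|g|\leq\one_X$ put $g_k=g\one_{X_k}$. We claim that
\beq\label{antichain}
\Big\|\sum_kA_k^*g_k\Big\|_2^2\ll\theta^3|X|.
\eeq
Choosing $g$ to be the sign of $A_{k(x)}f(x)$ then gives $\eta|X|\ll|F|^{1/2}\theta^{3/2}|X|^{1/2}$, and so $|X|\ll\theta|F|$, as required.

To prove \eqref{antichain}, decompose each set $X_k\cap I$, $I\in\Dcal_k$, in stages $j=1,2,\ldots$. At stage $j$, use \eqref{inv_k} to remove pieces until the remaining set $E$ has $\|\one_EA_k\|\leq2^{-j}$. Let $X_k^j$ be the union over $I$ of the pieces removed at stage $j$. Then $\|\one_{X_k^j}A_k\|\ll2^{-j}$. By \eqref{low_dens}, $X_k^j$ is empty for $j\leq j_0$. The points that are never removed contribute nothing to $A_k^*g_k$.

Expand the square in \eqref{antichain}, and let $L_j\approx C\log H_j$. We must bound the inner products $\langle A_k^*(g\one_{X_k^j}),A_l^*g_l\rangle$, summed over $j>j_0$ and $l\leq k$; the terms with $l=k$ are counted once and the others twice. By Cauchy-Schwarz, the terms with $k-2L_j<l\leq k$ contribute $\ll\sum_{j>j_0}L_j2^{-j}|X|\ll\theta^3|X|$.

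For the other terms, fix a piece $X'\subset I\in\Dcal_k$ removed at stage $j$, with associated function $q$. Put
\[
h=\sum_{l\leq k-2L_j}A_l^*g_l,\qquad v=e^{iq}A_k^*(g\one_{X'}).
\]
Since the $X_l$ are disjoint, duality and the $L^2$ bound for $\Mcal$ give $\|h\|_{L^2(I^*)}\ll|I|^{1/2}$. The function $v$ is supported in $I^*$, and $\|v\|_1\leq|X'|$. It lies in the range of the adjoint of an average with phases $P_x-q|_x$, $x\in X'$. So Lemma \ref{lemma_avg}(iv) gives
\[
|\langle e^{-iq}(1-\E_{k-L_j})v,h\rangle|\ll(H_j2^{-L_j})^c|I|\ll2^{-j}|X'|.
\]
Next, for $J\in\Dcal_{k-L_j}$ we have
\[
|\langle e^{-iq}\one_J,h\rangle|\leq\int_{\{x\in X:\,k(x)\leq k-2L_j\}}|A_{k(x)}(e^{-iq}\one_J)(x)|\,dx.
\]
The points for which $I_{k(x)}(x)^*$ meets both $J$ and its complement contribute $O(2^{-L_j}|J|)$. At the other points of $J$, the integrand is $\ll\min(1,\|P_x-q|_x\|_{k(x)}^{-c})$ by Lemma \ref{lemma_an}(c). By \eqref{low_dens} they contribute $O(H^{-c}|J|)$. Therefore
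\[
|\langle e^{-iq}\E_{k-L_j}v,h\rangle|\ll(2^{-L_j}+H^{-c})\|v\|_1\ll\theta^3|X'|.
\]
The pieces $X'$ are disjoint, so summing over them proves \eqref{antichain}.

\subsection{Points of type (B)}
Let $N=\lceil\theta^{-C}\rceil$ and $H=N^C$. Consider the pairs $(J,q)$ with $k_{\min}-\ell\leq k(J)\leq0$ and $|\avg_Je^{iq}f|>\eta$. Working from large scales to small ones, select such a pair whenever two conditions hold: fewer than $N$ previously selected pairs $(J',q')$ have $J'\supset J$, and each of these satisfies $\|q-q'\|_J>H$.

By Lemma \ref{lemma_an}(c), $|\int_Je^{i(q-q')}|\ll H^{-c}|J|$ for such pairs. Cauchy-Schwarz then gives, with sums over the selected pairs,
\[
\eta\sum|J|\ll|F|^{1/2}\Big((1+NH^{-c})\sum|J|\Big)^{1/2}.
\]
Hence $\sum|J|\ll\eta^{-2}|F|$. The set $\Omega$ of points lying in the boxes of at least $N$ selected pairs has measure $\ll N^{-1}\eta^{-2}|F|$.

Suppose that (B) holds at $(x,k)$ for the pair $(J,q)$. If $J\subset\Omega$, then $M\one_\Omega(x)\gg\eta^C$. Such points form a set of measure $\ll\theta|F|$, which we add to $X$. Otherwise some selected $(J',q')$ has $J\subset J'$ and $\|q-q'\|_J\leq H$. By Lemma \ref{lemma_an}(b),
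\[
\|P_x-q'|_x\|_k\leq1+\|q-q'\|_{I_k(x)^*}\ll\eta^{-C}H.
\]
Thus, for each selected $(J',q')$, it suffices to add to $\Lcal$ the $O(1)$ pairs $(I,q')$ with $k(I)=\min(k(J')+\ell,0)$ and $I^*\cap J'\neq\emptyset$. Their boxes have total measure $\ll\eta^{-C}|F|$. This completes the deduction of Theorem \ref{thm_list}.

\section{Step 3: From local to global structure}\label{sec_step3}

We will consider the following local version of Theorem \ref{thm_inverse}, for a cube $S\subset T_0$.
\begin{enumerate}[label=(L)]
\item For each small $\ep>0$ there is a $D$ with this property. Suppose that $\Lam\geq\max(Z_\del,r_S^{-1/\ep})$, that $\|P_x\|_{T_0}\leq\Lam$ on $E$, and that $\|\one_EA_S\|\geq\del$. Then \eqref{inv_concl} holds for some cube $T\subset S$ with $r_T\approx\Lam^{-\ep}$, some $T$-cell $\Pi$, and some real polynomial $q$ of degree at most $D$. The constants in $Z_\del$ may depend on $\ep$.
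\end{enumerate}
The \emph{moment map} of degree $d$ is $\mu(y)=(y^\alpha)_{1\leq|\alpha|\leq d}$. We always pair it with the space of real polynomials of degree at most $d$ that vanish at the origin.

\begin{prop}\label{prop_moment}
For every $d$, the moment map satisfies (L) with $S=T_0$.
\end{prop}

In this section we deduce Theorem \ref{thm_inverse} from Proposition \ref{prop_moment}. The main tool is the next result, which we will use twice: first for the moment map, and then for $\ga$.

\begin{prop}\label{prop_global}
Given $\ga$ and $\Pcal$, there are $\ep>0$ and a finite-dimensional translation invariant space $\Wcal$ of real-valued real-analytic functions, with $w|_x\in\Pcal$ for all $w\in\Wcal$ and all $x$, such that the following holds. Suppose that $S$ satisfies (L), that $\Lam\geq\max(Z_\del,r_S^{-1/\ep})$, and that $\|\one_EA_S\|\geq\del$. Then for some $w\in\Wcal$,
\[
\|\one_{E_w}A_S\|\gg\del,\qquad\text{where }E_w=\{x\in E:\|P_x-w|_x\|_{T_0}\leq\Lam\}.
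\]
The constants depend on $S$ only through those in (L). For the moment map, $\Wcal$ consists of polynomials.
\end{prop}

\subsection{A differential equation for the symmetries}

\begin{lemma}\label{lemma_ode}
There are a real monic polynomial $\chi$, an integer $N$, and a real-analytic function $\Delta\not\equiv0$ on $T_0$, such that for all smooth real $q$, all $x\in\R^m$, $y\in T_0$ and $1\leq j\leq m$,
\[
|\Delta(y)|\,|(\chi(\partial_j)q)(x-\ga(y))|\ll\sum_{|\kappa|\leq N}d_y(\partial^\kappa q,x),
\]
where
\[
d_y(q,x)^2=\min_{P\in\Pcal}\sum_{1\leq|\beta|\leq N}|\partial^\beta(P-q|_x)(y)|^2.
\]
For the moment map, $\chi$ is a monomial.
\end{lemma}

\begin{proof}
Fix $y$. Let $\ell$ range over the functionals $\sum_\beta c_\beta\partial^\beta|_y$ of finite order that annihilate $\R+\Pcal$. By the chain rule, $\ell(q|_x)=(s_\ell(\partial)q)(x-\ga(y))$, where $s_\ell(\zeta)=e^{\zeta\cdot\ga(y)}\ell(e^{-\zeta\cdot\ga})$ is a polynomial in $\zeta$. By analyticity, the common zero set of the $s_\ell$ in $\C^m$ is
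\[
\mathcal Z=\{\zeta:e^{-\zeta\cdot\ga}\in\C+\Pcal\otimes\C\},
\]
which does not depend on $y$.

This set is bounded. Indeed, given a sequence $\zeta_i\in\mathcal Z$, normalize the functions $e^{-\zeta_i\cdot\ga}$ in the finite-dimensional space $\C+\Pcal\otimes\C$, and pass to a subsequence with a nonzero limit. On a small cube where the limit does not vanish, the logarithmic derivatives $\zeta_i\cdot\nabla\ga$ are bounded. Since the components of $\ga$ are independent, the $\zeta_i$ are bounded. A bounded algebraic variety in $\C^m$ is finite, so $\mathcal Z$ is finite. For the moment map, $\mathcal Z=\{0\}$.

Let $\chi_0$ be the real monic polynomial whose roots are the coordinates of the points of $\mathcal Z$. By the Nullstellensatz, for each $y$ there are $\nu$ and $N$ such that every $\chi_0(\zeta_j)^\nu$ equals a finite sum $\sum g_is_{\ell_i}$, with $g_i$ real polynomials of degree at most $N$ and $\ell_i$ of order at most $N$. Some pair $(\nu,N)$ occurs for a set $Y$ of points $y$ of positive measure. Put $\chi=\chi_0^\nu$.

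Let $v$ be the vector consisting of the derivatives of $q$ of order at most $2N$ at $x-\ga(y)$, together with arbitrary $P_\kappa\in\Pcal$ for $|\kappa|\leq N$. The numbers $\partial^\beta(P_\kappa-(\partial^\kappa q)|_x)(y)$, $1\leq|\beta|\leq N$, form a vector $\mathbf M(y)v$, where the matrix $\mathbf M(y)$ is analytic in $y$. Also $(\chi(\partial_j)q)(x-\ga(y))=\lam_j(v)$ for a fixed linear form $\lam_j$. By the preceding paragraph, $\lam_j$ lies in the row space of $\mathbf M(y)$ for $y\in Y$.

Let $\Delta$ be a minor of $\mathbf M$ of maximal size among those that do not vanish identically. After we adjoin the row $\lam_j$, all larger minors vanish on $Y$, and hence identically. By Cramer's rule, $\Delta(y)\lam_j$ is a combination of the rows of $\mathbf M(y)$ with analytic coefficients. The lemma follows by minimizing over the $P_\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_global}}
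Let $\Wcal_0$ be the space of real solutions of $\chi(\partial_j)w=0$, $1\leq j\leq m$. It is a finite-dimensional translation invariant space of exponential polynomials. Let
\[
\Wcal=\{w\in\Wcal_0:w|_x\in\Pcal\text{ for all }x\}.
\]
By locality and translation invariance we may assume that $E\subset[0,1]^m$. In this proof the exponents $c,C$ in powers of $\Lam$ do not depend on $\ep$. Constants that depend on $\ep$ are absorbed by taking $\Lam$ large.

\emph{Finding an exact symmetry.} Assume the hypotheses of (L), with $\Lam$ so large that the quantities $Z_\del$ below are at most $\Lam^\ep$. We claim that for some $w\in\Wcal$,
\beq\label{one_step}
|\{x\in E:\|P_x-w|_x\|_{T_0}\leq\Lam^{C\ep}\}|\geq\Lam^{-C\ep}.
\eeq
Take $T$, $\Pi$ and $q$ from (L). There is a cube $V$, of side between $\Lam^{-C\ep}$ and $1$, in which the set in \eqref{inv_concl} has density $\geq1/Z_\del$. Call its part in $V$ the set $E'$. By Lemma \ref{lemma_an}(b) we may choose $y_0\in T$ with $|\Delta(y_0)|\geq\Lam^{-C\ep}$. By Lemma \ref{lemma_an}(a), for $x\in E'$ and $\beta\neq0$ of any fixed order,
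\beq\label{jets}
|\partial^\beta(P_x-q|_x)(y_0)|\leq\Lam^{C\ep}.
\eeq
Thus $d_{y_0}(q,x)\leq\Lam^{C\ep}$ on $E'$.

Now $d_{y_0}(q,x)$ is the length of a vector of polynomials in $x$ of degree at most $D$, and applying $\partial_x^\kappa$ to this vector replaces $q$ by $\partial^\kappa q$. By Lemma \ref{lemma_an}(d) for polynomials, the vector is bounded by $Z_\del\Lam^{C\ep}$ on all of $V$. By Lemma \ref{lemma_an}(a), its derivatives of any fixed order are bounded by $\Lam^{C\ep}$. Lemma \ref{lemma_ode} shows that the polynomials $\chi(\partial_j)q$, and hence their derivatives of any fixed order, are bounded by $\Lam^{C\ep}$ on $V-\ga(y_0)$.

Choose $w\in\Wcal_0$ such that the vector $\mathbf v=(\partial^\kappa(q-w))$, indexed by the $\kappa$ with all $\kappa_j<\deg\chi$, vanishes at the center of $V-\ga(y_0)$. On this cube $|\nabla\mathbf v|\ll|\mathbf v|+\Lam^{C\ep}$. By Gronwall's inequality and the differential equations, $q-w$ and its derivatives of any fixed order are bounded there by $\Lam^{C\ep}$. So \eqref{jets} holds with $w$ in place of $q$. The functions $P_x-w|_x$ lie in a space independent of $\ep$, and Lemma \ref{lemma_an}(a) gives $\|P_x-w|_x\|_{T_0}\leq\Lam^{C\ep}$ on $E'$.

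Finally, the coordinates of $w|_x$ modulo $\Pcal$ belong to $\Wcal_0$, as functions of $x$. They are at most $\Lam^{C\ep}$ on $E'$, and hence on $[0,1]^m$ by Lemma \ref{lemma_an}(d). The linear map taking $w$ to these coordinates has kernel $\Wcal$. So $w$ is within $\Lam^{C\ep}$ of $\Wcal$, and \eqref{one_step} follows.

\emph{Decreasing the size of the phases.} Suppose that $\|P_x\|_{T_0}\leq\Lam$ on $E$, where $\Lam\geq r_S^{-1/\ep}$ is large. The claim applies with $\del=\omega(\Lam):=\exp(-c\log^c\Lam)$, where here $c$ may depend on $\ep$. Using it repeatedly, we partition $E$ into $E_0,E_1,\ldots,E_J$, where $J\leq\Lam^{C\ep}$ and $\|\one_{E_0}A_S\|\leq\omega(\Lam)$, and where $\|P_x-w_i|_x\|_{T_0}\leq\Lam^{C\ep}$ on $E_i$ for some $w_i\in\Wcal$.

Write $A^{(i)}=\one_{E_i}A_S=e^{-iw_i}B_ie^{iw_i}$, so that $B_i$ has phases of size at most $\Lam^{C\ep}$. Let $V_0$ be a fixed cube containing a neighborhood of $[0,1]^m-\ga(T_0)$. We claim that
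\beq\label{orth}
\|A^{(i)}(A^{(j)})^*\|\ll\Lam^{-c}\qquad\text{if }\|w_i-w_j\|_{V_0}>\Lam^{1/2}.
\eeq
Let $\E$ be the conditional expectation for a grid of cubes of side $\Lam^{-1/4}$. For small $\ep$, Lemma \ref{lemma_avg}(iv) gives $\|B_i(1-\E)\|\ll\Lam^{-c}$, and likewise for $B_j$. So it suffices to bound $\|B_i\mathfrak m\|$, where $\mathfrak m$ is multiplication by the function $\E(e^{i(w_i-w_j)})$. By Lemma \ref{lemma_an}(d), $|\nabla(w_i-w_j)|\geq\Lam^{3/8}$ outside a subset of $V_0$ of measure $\ll\Lam^{-c}$. Outside this subset, $|\mathfrak m|\ll\Lam^{-c}$ by Lemma \ref{lemma_an}(a) and (c). Since $S$-cells have measure $\geq\Lam^{-C\ep}$, Lemma \ref{lemma_avg}(i) handles the exceptional subset. This proves \eqref{orth}.

Join $i$ to $j$ if $\|w_i-w_j\|_{V_0}\leq\Lam^{1/2}$. The functions $w_i$ in one connected component of this graph lie within $J\Lam^{1/2}$ of each other. Since the sets $E_i$ are disjoint, \eqref{orth} gives
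\[
\Big\|\sum_{i\geq1}A^{(i)}\Big\|^2\leq\max_{\text{components }\mathcal I}\Big\|\sum_{i\in\mathcal I}A^{(i)}\Big\|^2+O(J^2\Lam^{-c}).
\]
We now fix $\ep$ small enough. Then there is a $w\in\Wcal$ such that the set $E'\subset E$ on which $\|P_x-w|_x\|_{T_0}\leq\Lam^{2/3}$ satisfies
\[
\|\one_EA_S\|\leq\|\one_{E'}A_S\|+O(\omega(\Lam)+\Lam^{-c}).
\]
Conjugation by $e^{iw}$ preserves the norm and replaces $P_x$ by $P_x-w|_x\in\Pcal$, so this inequality can be iterated. For the value of $\Lam$ in the proposition, apply it successively with $\Lam^{(3/2)^i}$, starting from a large $i$ and descending to $i=1$. The errors add up to at most $c\del$ when $\Lam\geq Z_\del$. This proves Proposition \ref{prop_global}.

\subsection{From the moment map to $\ga$}

\begin{cor}\label{cor_fn}
For each $d$ there is a $D$ with this property. If $|f|\leq1$ is supported in a ball of fixed radius and
\[
\int\sup_{P\in\Pcal_d}\Big|\avg_{y\in T_0}f(x-\mu(y))e^{iP(y)}\Big|\,dx\geq\del,
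\]
then $|\int fe^{iq}|\geq1/Z_\del$ for some real polynomial $q$ of degree at most $D$.
\end{cor}

\begin{proof}
Choose $P_x$ with $\|A_{T_0}f\|_1\geq\del/2$. Only $x$ in a bounded set $E$ contribute. As long as $\|\one_EA_{T_0}\|\geq c\del$, Propositions \ref{prop_moment} and \ref{prop_global} and Lemma \ref{lemma_avg}(i) allow us to remove from $E$ a set of measure $\gg\del^C$ on which $\|P_x-w|_x\|_{T_0}\leq Z_\del$, for some $w\in\Wcal$. On one of the $O(\del^{-C})$ removed sets, $A_{T_0}f$ has $L^2$ norm $\gg\del^C$. By Lemma \ref{lemma_avg}(iii), the Fourier transform of $e^{iw}f$ has $L^2$ norm $\gg\del^C$ on the ball $|\xi|\leq Z_\del$. At some $\xi$ it is therefore at least $1/Z_\del$ in modulus. Take $q(x)=w(x)-\xi\cdot x$.
\end{proof}

\begin{lemma}\label{lemma_L}
For every $\ga$ and $\Pcal$, property (L) holds uniformly for all cubes $S\subset T_0$.
\end{lemma}

\begin{proof}
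Cut $S$ into equal cubes $T$ with $r_T\approx\Lam^{-\ep}$. One of them has $\|\one_EA_T\|\geq\del$. Make affine changes of variables in $y$ and $x$, so that $T$ becomes $T_0$, the center of $T$ is mapped to the origin, and $T$-cells become unit cubes. Denote the resulting map and operator by $\tilde\ga$ and $A$.

By Lemma \ref{lemma_avg}(ii) there is $|g|\leq\one_{E\cap\Pi}$ such that $f=A^*g$ satisfies $\langle Af,g\rangle=\|f\|_2^2\gg\del^C$. Note that $|f|\leq1$ and that $f$ is supported in a ball of bounded radius. By Lemma \ref{lemma_avg}(iii), the part of $f$ with frequencies $|\xi|\geq\Lam^2$ has $L^2$ norm $\ll\Lam^{-c}$.

Since $\|L_T^{-1}\|\ll r_T^{-N}$, for $d\geq N+3/\ep$ both $\tilde\ga$ and the rescaled phases differ from their Taylor polynomials of degree $d$ by $O(\Lam^{-2-\ep})$. Replacing them by these polynomials changes $\langle Af,g\rangle$ by $O(\Lam^{-c\ep})$, which is negligible as $\Lam\geq Z_\del$. The Taylor polynomial of $\tilde\ga$ is $\mathsf L\mu$, where $\mathsf L$ is a linear map with $|\mathsf L^t\xi|\approx|\xi|$.

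Let $\pi$ be the orthogonal projection onto $\ker\mathsf L$. For $C$ large, the function $f(\mathsf LX)\one_{|\pi X|\leq C}$ satisfies the hypothesis of Corollary \ref{cor_fn}, with $c\del^C$ in place of $\del$. So it correlates with a polynomial phase. Restricting to a suitable translate of $(\ker\mathsf L)^\perp$, we find a polynomial $q$ on $\R^m$ of degree at most $D$ with $|\int fe^{iq}|\geq1/Z_\del$. Insert the definition $f=A^*g$, and return to the original variables. We obtain
\[
\int_{E\cap\Pi}\Big|\avg_{y\in T}e^{i(q|_x(y)-P_x(y))}\Big|\,dx\geq|\Pi|/Z_\del.
\]
Now \eqref{inv_concl} follows from Lemma \ref{lemma_an}(c).
\end{proof}

To prove Theorem \ref{thm_inverse}, take $\ep$ and $\Wcal$ from Proposition \ref{prop_global}, and take $D$ from (L). Let $\Qcal$ be the sum of $\Wcal$ and the polynomials of degree at most $D$. Given $T$, put $\Lam=\max(Z_\del,r_T^{-1/\ep})$. Apply Proposition \ref{prop_global} with $S=T$, and then apply (L) to the phases $P_x-w|_x$ on $E_w$. This gives \eqref{inv_concl} for some $q\in\Qcal$ and a subcube $T'\subset T$ with $r_{T'}\approx\Lam^{-\ep}\geq r_T/Z_\del$. By Lemma \ref{lemma_an}(b), a $T'$-cell is covered by $O(1)$ $T$-cells and has at least $1/Z_\del$ times their measure. The same lemma gives $\|P_x-q|_x\|_T\leq Z_\del\|P_x-q|_x\|_{T'}$. Theorem \ref{thm_inverse} follows.

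\section{Step 4: Control by a Gowers norm}\label{sec_step4}

In this section and the next, $\ga=\mu$ is the moment map of degree $d$, and $m$ is the number of its components. If $T$ has center $y_T$, then $\mu(y_T+r_Ty)=\mu(y_T)+L_T\mu(y)$ for a matrix $L_T$, which we use to define $T$-cells. It satisfies $\|L_T^{-1}\|\ll r_T^{-d}$.

Write $\Delta_hf=f\,\overline{f(\cdot+h)}$. For a compactly supported function $f$, the Gowers norms are given by
\[
\|f\|_{U^s}^{2^s}=\int\Delta_{h_1}\cdots\Delta_{h_s}f(x)\,dx\,dh_1\cdots dh_s.
\]

\begin{prop}\label{prop_gowers}
Let $s\geq1$, and let $|g|\leq1$ be supported in a ball of fixed radius. If $\|A_{T_0}^*g\|_{U^{s+1}}\geq\del$, then for some real polynomial $q$ of degree at most $s$,
\[
|\{x:g(x)\neq0,\ \|P_x-q|_x\|_{T_0}\leq Z_\del\}|\geq1/Z_\del.
\]
\end{prop}

In this section we deduce Proposition \ref{prop_moment} from Proposition \ref{prop_gowers}. Define
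\[
\Ncal_\Lam(f)=\int\sup_{\|P\|_{T_0}\leq\Lam}\Big|\avg_{y\in T_0}f(x-\mu(y))e^{iP(y)}\Big|\,dx.
\]

\subsection{Differences have smaller phases}

\begin{lemma}\label{lemma_diff}
Let $\del$ be small, let $1/\eta$ be an integer with $\eta\leq\del^C$, and let $\Lam\geq\eta^{-3}$. Let $\Pi$ be a parallelepiped of diameter at most $\eta^{d}$. If $|f|\leq1$ is supported in a fixed ball and $\Ncal_\Lam(f)\geq\del$, then
\[
\avg_{h\in\Pi-\Pi}\Ncal_{\eta^{1/2}\Lam}(\Delta_hf)\geq\del^C.
\]
\end{lemma}

\begin{proof}
Choose $P_x$ with $\|P_x\|_{T_0}\leq\Lam$, and $|g|\leq1$ supported in a fixed ball, such that $\langle A_{T_0}f,g\rangle\geq\del/2$. Put $H=\del^{-C_1}$ with $C_1$ large. We may assume that $\eta$ is smaller than any required power of $1/H$. Let $f_0$ be the part of $f$ with frequencies $|\xi|\leq H\Lam$. By Lemma \ref{lemma_avg}(iii), $\|A_{T_0}(f-f_0)\|_2\ll H^{-c}$.

Cut $T_0$ into cubes $T$ with $r_T=\eta$. Let $\tau_T(x)\in\eta\Lam\Z^n$ be a lattice point nearest to $\nabla P_x(y_T)$. Let $\rho=1/(H^2\eta\Lam)$, and let $\varphi_\rho$ be a smooth probability density on $\R^n$ adapted to the ball of radius $\rho$. For $\tau\in\eta\Lam\Z^n$ define
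\[
S_\tau f_0(x)=\int f_0(x-D\mu(y_T)u)e^{i\tau\cdot u}\varphi_\rho(u)\,du.
\]
By Plancherel, $\sum_\tau\|S_\tau f_0\|_2^2\ll(\rho\eta\Lam)^{-n}=H^{2n}$.

In the definition of $A_Tf_0$, replace $y$ by $y+u$ and average against $\varphi_\rho(u)$. This causes an $L^2$ error $O(\rho/\eta)$. Replacing $P_x(y+u)$ by $P_x(y)+\tau_T(x)\cdot u$ causes an error $O(\rho\eta\Lam)$. Replacing $\mu(y+u)$ by $\mu(y)+D\mu(y_T)u$ causes an error $O(\rho\eta H\Lam)$, by the frequency support of $f_0$. All three errors are $O(1/H)$. Up to such an error, then,
\beq\label{freq_loc}
|A_Tf_0(x)|\leq\avg_{y\in T}|S_{\tau_T(x)}f_0(x-\mu(y))|.
\eeq

Tile $\R^m$ by $T$-cells. Call $x$ \emph{$T$-popular} if $\tau_T$ takes the value $\tau_T(x)$ on a proportion at least $H^{-C_2}$ of the cell containing $x$. For each $\tau$, apply Lemma \ref{lemma_avg}(i) to the set of unpopular points with $\tau_T(x)=\tau$, and sum the squares. If $C_2$ is large, \eqref{freq_loc} shows that $A_Tf_0$ has $L^2$ norm $O(1/H)$ on the set of unpopular points.

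Let $E'$ be the set of points that are $T$-popular for a proportion at least $1/H$ of the cubes $T$. Since $A_{T_0}=\avg_TA_T$, Cauchy-Schwarz in $T$ gives $\|\one_{(E')^c}A_{T_0}f_0\|_2\ll H^{-1/2}$. Therefore
\beq\label{Eprime}
|\langle A_{T_0}f,g\one_{E'}\rangle|\geq\del/4.
\eeq

Now tile $\R^m$ by translates of $\Pi$, and fix one tile. For each $T$ it meets $O(1)$ $T$-cells, so $\tau_T$ takes $O(H^{C_2})$ values at its $T$-popular points. Let $x_1,\ldots,x_J$ be points of $E'$ in this tile whose phases are pairwise at distance at least $\eta^{1/2}\Lam/2$ in $\|\cdot\|_{T_0}$. Consider the sets
\[
\Sigma_i=\{(T,\tau_T(x_i)):x_i\text{ is $T$-popular}\},
\]
and give each pair the mass $\eta^n$. Every $\Sigma_i$ has mass at least $1/H$, and their union has mass $O(H^{C_2})$. If $\tau_T(x_i)=\tau_T(x_j)$, then $|\nabla(P_{x_i}-P_{x_j})|\ll\eta\Lam$ on $T$. So by Lemma \ref{lemma_an}(d), $\Sigma_i\cap\Sigma_j$ has mass $O(\eta^c)$ for $i\neq j$. Cauchy-Schwarz gives
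\[
(J/H)^2\ll H^{C_2}(J+J^2\eta^c),
\]
and hence $J\ll H^{C_2+2}$.

Taking a maximal separated family in each tile, we can split $E'$ into $O(H^{C_2+2})$ sets, such that $\|P_x-P_{x'}\|_{T_0}\leq\eta^{1/2}\Lam$ whenever $x,x'$ lie in the same set and the same tile. By \eqref{Eprime}, one of these sets $E''$ has $|\langle A_{T_0}f,g\one_{E''}\rangle|\geq\del^C$. Only $O(1/|\Pi|)$ tiles $\Pi'$ contribute. By Cauchy-Schwarz in $\Pi'$ and $y$,
\[
\del^{C}\ll\frac1{|\Pi|}\sum_{\Pi'}\avg_{y\in T_0}\Big|\int_{\Pi'\cap E''}\overline{g(x)}f(x-\mu(y))e^{iP_x(y)}dx\Big|^2
\leq\frac1{|\Pi|}\int_{\Pi-\Pi}\Ncal_{\eta^{1/2}\Lam}(\Delta_hf)\,dh.
\]
In the last step we expanded the square and wrote the second variable as $x+h$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_moment}}
Assume the hypotheses of (L) with $S=T_0$. By Lemma \ref{lemma_avg}(ii) there is $|g|\leq\one_E$, supported in a ball of fixed radius, with $\|A_{T_0}^*g\|_2^2\gg\del^C$. Cut $T_0$ into equal cubes $T$ with $r_T\approx\Lam^{-\ep}$. Since
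\[
\avg_T\langle A_{T_0}A_T^*g,g\rangle=\|A_{T_0}^*g\|_2^2,
\]
we can fix $T$ such that $f=A_T^*g$ satisfies $\Ncal_\Lam(f)\gg\del^C$.

Let $\Pi$ be a $T$-cell, and take $\eta\approx\Lam^{-\ep/(d+5)}$. Then $\Pi$ has diameter at most $\eta^{d+4}$. After $s=O_\ep(1)$ applications of Lemma \ref{lemma_diff}, the bound on the phases falls below $\eta^{-3}$. At each stage we retain the set of $h$ for which the integrand in the conclusion is at least half its lower bound. The condition $\eta\leq\del^C$ holds throughout because $\Lam\geq Z_\del$. We obtain
\[
\avg_{h_1,\ldots,h_s\in\Pi-\Pi}\Ncal_{\eta^{-3}}(\Delta_{h_1}\cdots\Delta_{h_s}f)\gg\del^C.
\]
Let $\E$ be the conditional expectation for a tiling by translates of $\Pi$. By Lemma \ref{lemma_avg}(iv), $\Ncal_{\eta^{-3}}(f')\ll\|\E f'\|_2+\eta^c$ for each function $f'$ that occurs here. So some tile $\Pi'$ satisfies
\beq\label{loc_gowers}
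\avg_{h_1,\ldots,h_s\in\Pi-\Pi}\Big|\avg_{\Pi'}\Delta_{h_1}\cdots\Delta_{h_s}f\Big|^2\gg\del^C.
\eeq

This expression involves only the values of $g$ on $O_s(1)$ neighboring $T$-cells, and we set $g$ equal to zero elsewhere. Make the affine changes of variables that take $T$ to $T_0$ and $\Pi'$ to $[0,1]^m$. They take $f$ to a function of the form $A_{T_0}^*g$, with new polynomial phases. By H\"older's inequality on the Fourier side, $|\int_{[0,1]^m}f'|\ll\|\widehat{f'}\|_4\approx\|f'\|_{U^2}$. Thus \eqref{loc_gowers} implies $\|A_{T_0}^*g\|_{U^{s+2}}\gg\del^C$. We apply Proposition \ref{prop_gowers}, pass to a single cell, and undo the change of variables. This gives \eqref{inv_concl}, and proves Proposition \ref{prop_moment}.

\section{Step 5: From nilsequences to polynomial phases}\label{sec_step5}

It remains to prove Proposition \ref{prop_gowers}. In this section we abbreviate $Z_\del$ to $Z$, and write $e(t)=e^{2\pi it}$.

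\subsection{Results on nilsequences}
We use the terminology of \cite[\S2]{Len23}. A nilsequence on $\Z^l$ is a function $\psi(X)=\Phi(\bg(X)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold, $\bg:\Z^l\to G$ is a polynomial sequence, and $\Phi$ is Lipschitz. We call $\psi$ \emph{tame} if the filtration has bounded degree, $\dim G\ll\log^C(2/\del)$, and both the complexity of $G/\Gamma$ and the Lipschitz norm of $\Phi$ are at most $Z$. Let $G_{(j)}$ denote the $j$-th term of the lower central series.

For a box $B\subset\Z^l$ with sides $N_1,\ldots,N_l$ and a real polynomial $p(X)=\sum_\kappa p_\kappa\binom X\kappa$, put
\[
\|p\|_{C^\infty(B)}=\max_{\kappa\neq0}N_1^{\kappa_1}\cdots N_l^{\kappa_l}\|p_\kappa\|_{\R/\Z}.
\]
Passing to the monomial basis, or translating $B$ by a bounded multiple of its size, affects this only through bounded factors and multiplication of $p$ by a bounded integer. All our boxes will have sides that are as large as we please. We need the following facts.

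\begin{enumerate}[label=(N\arabic*)]
\item \cite[Theorem 1.2]{LSS24} If $|f|\leq1$ on an interval of integers and its normalized $U^{s+1}$ norm is $\gg\del$, then $|\avg f\psi|\geq1/Z$ for a tame nilsequence $\psi$ of degree $s$.

\item \cite[main theorem]{Len23} Let $\psi$ be tame, with $G$ of step $j$. Suppose that $\Phi(hx)=e(\xi(h))\Phi(x)$ for $h\in G_{(j)}$, where $\xi\neq0$ has size at most $Z$. If $|\avg_B\psi|\geq1/Z$, then there are at most $\dim G$ horizontal characters $\eta_i:G\to\R$, of size at most $Z$, such that $\|\eta_i\circ\bg\|_{C^\infty(B)}\leq Z$ and $\xi$ vanishes on $G'_{(j)}$, where $G'=\bigcap_i\ker\eta_i$.

\item \cite[Lemma A.1 and Appendix B]{Len23} Let $\psi$ be tame, and let $\eta_i$ be horizontal characters of size at most $Z$ with $\|\eta_i\circ\bg\|_{C^\infty(B)}\leq Z$. Then $\bg=\epsilon\,\bg'\varrho$, where $\bg'$ is a polynomial sequence in $G'=\bigcap_i\ker\eta_i$, the factor $\epsilon$ is $Z$-smooth on $B$, and $\varrho$ is $Z$-rational with $\varrho\Gamma$ periodic of period at most $Z$. Tameness is preserved when we translate $\Phi$ by an element of size at most $Z$, restrict it to a $Z$-rational subgroup, or pass to the quotient by a $Z$-rational normal subgroup under which it is invariant.

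\item \cite[Lemmas A.5 and A.6]{Len23} Let $\psi$ be tame, with $G$ of step $j$. Up to any prescribed uniform error of the form $1/Z$, the function $\Phi$ is a sum of at most $Z$ functions of Lipschitz norm at most $Z$, each of which has a $G_{(j)}$-frequency $\xi$ of size at most $Z$, in the sense of (N2). For $j=1$ these are multiples of characters of the torus.

\item \cite[Lemma 4.5]{GT12} Suppose that a real polynomial $p$ of bounded degree in one variable is within $\epsilon\leq\del'/4$ of an integer on a proportion $\del'$ of an interval $B$. Then $\|kp\|_{C^\infty(B)}\ll\epsilon(\del')^{-C}$ for some integer $1\leq k\ll(\del')^{-C}$.
\end{enumerate}

\subsection{Discretization}
By Lusin's theorem we may alter $g$ and $P_x$ on a set of arbitrarily small measure so as to make them continuous. This changes $\|A_{T_0}^*g\|_{U^{s+1}}$ and the measure in the conclusion by arbitrarily small amounts. So we assume that they are continuous, and that the support of $g$ is near the origin.

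Let $N$ be a very large integer. Identify $X\in\Z^m$ with the point $x=(N^{-|\alpha|}X_\alpha)_\alpha$. Let $B_0=\Z^n\cap(-N,N]^n$ and $B=\Z^m\cap\prod_\alpha[-CN^{|\alpha|},CN^{|\alpha|}]$, and put
\[
F_N(X)=\avg_{u\in B_0}g(X+\mu(u))e^{-iP_{X+\mu(u)}(u/N)}.
\]
We take $C$ so large that $B$ contains the supports of $g$ and $F_N$. These Riemann sums converge uniformly to $A_{T_0}^*g$, so the normalized $U^{s+1}$ norm of $F_N$ on $B$ is $\gg\del$.

Expansion in a mixed base gives a linear map $\Z^m\to\Z$ that is injective on $B+B$ and takes $B$ into an interval of length $O(|B|)$. Such a map preserves additive parallelepipeds. Applying (N1) and composing with this map, we find a tame nilsequence $\psi$ of degree $s$ on $\Z^m$ with
\beq\label{corr}
\Big|\avg_{X\in B}F_N(X)\psi(X)\Big|\geq1/Z.
\eeq
By the definition of $F_N$, \eqref{corr} implies that for a proportion at least $1/Z$ of the points $X\in B$,
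\beq\label{corr_X}
|g(X)|\geq1/Z\qquad\text{and}\qquad\Big|\avg_{u\in B_0}\psi(X-\mu(u))e^{-iP_X(u/N)}\Big|\geq1/Z.
\eeq

\begin{lemma}\label{lemma_major}
Let $p$ be a real polynomial on $\Z^m$ of degree at most $s$, and let $N$ be large in terms of $H$ and $Z$. If $\|p(X-\mu(\cdot))\|_{C^\infty(B_0)}\leq H$ for a proportion at least $1/Z$ of the points $X\in B$, then $\|kp\|_{C^\infty(B)}\leq ZH$ for some integer $1\leq k\leq Z$.
\end{lemma}

\begin{proof}
Give $X_\alpha$ the weight $|\alpha|$ and each $u_i$ the weight $1$. After multiplying $p$ by a bounded integer, we work with monomials. For $\beta\neq0$, the coefficient of $u^\beta$ in $p(X-\mu(u))$ is a polynomial in $X$, which is within $O(HN^{-|\beta|})$ of an integer for the given points $X$.

Apply (N5) in one variable at a time, choosing a common multiplier at each stage by pigeonholing. The constant coefficient in that variable is controlled as well, since the polynomial is near an integer at some point. We obtain $k\leq Z$ such that every coefficient of weight $w$ in $k(p(X-\mu(u))-p(X))$ is within $ZHN^{-w}$ of an integer.

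The linear map $p\mapsto p(X-\mu(u))-p(X)$ has integer entries and preserves weights. It is injective modulo constants, because $\mu(\R^n)$ generates $\R^m$ as a group. It therefore has a fixed rational left inverse that preserves weights, and the lemma follows.
\end{proof}

\subsection{Lowering the step}
Suppose that \eqref{corr} holds with $G$ of step $j\geq2$. We show that it also holds for a tame nilsequence of degree $s$ and step at most $j-1$.

By (N4) we may assume that $\Phi$ has a $G_{(j)}$-frequency $\xi$. If $\xi=0$, we pass to $G/G_{(j)}$. Otherwise choose a one-parameter subgroup $z(t)$ of $G_{(j)}$ with $\xi(z(t))=t$. The summand in \eqref{corr_X} is then $\Phi(\bg_X(u)\Gamma)$, where
\[
\bg_X(u)=z(-P_X(u/N)/2\pi)\,\bg(X-\mu(u)).
\]
If $(G_i)$ is the filtration of $G$, then $\bg_X$ is a polynomial sequence for the filtration $(G_{\lceil i/d\rceil})$, which has bounded degree.

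Apply (N2) to each $\bg_X$ for which \eqref{corr_X} holds. There are at most $Z$ possible families of characters $\eta_i$, so one family serves for a proportion at least $1/Z$ of the points $X$. Since $j\geq2$, horizontal characters vanish on $z(t)$. Thus the phases $P_X$ disappear, and $\|(\eta_i\circ\bg)(X-\mu(\cdot))\|_{C^\infty(B_0)}\leq Z$ for these $X$. By Lemma \ref{lemma_major}, after replacing each $\eta_i$ by a multiple, we have $\|\eta_i\circ\bg\|_{C^\infty(B)}\leq Z$. The common kernel $G'$ is unchanged.

Factor $\bg=\epsilon\,\bg'\varrho$ as in (N3). Partition $B$ into at most $Z$ sets of comparable size, each the intersection of a sub-box and a residue class. We arrange that on each set $\varrho\Gamma$ is a constant $\varrho_0\Gamma$, and that $\epsilon$ is so close to a constant $\epsilon_0$ that replacing it by $\epsilon_0$ changes $\psi$ by less than half the right side of \eqref{corr}. Here $\epsilon_0$ and $\varrho_0$ have size at most $Z$. On one of these sets $B'$, the function $F_N$ has correlation at least $1/Z$ with
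\[
\psi'(X)=\Phi\big(\epsilon_0\varrho_0\cdot\varrho_0^{-1}\bg'(X)\varrho_0\Gamma\big).
\]
The subgroup $G'$ contains $[G,G]$ and so is normal. Hence $\varrho_0^{-1}\bg'\varrho_0$ takes values in $G'$. The function $h\mapsto\Phi(\epsilon_0\varrho_0h\Gamma)$ on $G'$ is invariant under $G'_{(j)}$, because this subgroup is central in $G$ and $\xi$ vanishes on it. So $\psi'$ is a tame nilsequence on $G'/G'_{(j)}$, which has step at most $j-1$.

Finally, approximate $\one_{B'}$ in $L^1(B)$ by a trigonometric polynomial whose coefficients have absolute sum at most $Z$. We obtain \eqref{corr} for the product of $\psi'$ and a linear phase. This product is again tame and of step at most $j-1$.

\subsection{Completing the proof of Proposition \ref{prop_gowers}}
After at most $s-1$ reductions, $G$ is abelian. By (N4) we may then take $\psi=e(p)$ in \eqref{corr}, where $p$ is a real polynomial of degree at most $s$. Apply (N2) with $G=\R$ to \eqref{corr_X}, and pigeonhole. There is an integer $1\leq k\leq Z$ such that
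\beq\label{weyl}
\big\|k\big(p(X-\mu(\cdot))-P_X(\cdot/N)/2\pi\big)\big\|_{C^\infty(B_0)}\leq Z
\eeq
for a proportion at least $1/Z$ of the points $X\in B$, all satisfying $|g(X)|\geq1/Z$.

The phases $P_X$ are bounded independently of $N$. So Lemma \ref{lemma_major} applies to $kp$, with a value of $H$ independent of $N$. After replacing $k$ by a multiple, still at most $Z$, we can write $kp$ as the sum of a constant, a polynomial with integer coefficients, and a polynomial $kq(x)/2\pi$. Here $q$ is regarded as a polynomial in $x=(N^{-|\alpha|}X_\alpha)_\alpha$, and its coefficients are bounded independently of $N$.

By \eqref{weyl}, the coefficient of $u^\beta$ in $k(q|_x-P_x)(u/N)/2\pi$ is within $ZN^{-|\beta|}$ of an integer. It is also $O(N^{-|\beta|})$, with a constant independent of $N$. For large $N$ that integer must be zero, and so $\|P_x-q|_x\|_{T_0}\leq Z$. By uniform continuity, this bound and the condition $g(x)\neq0$ persist on the lattice cells of the selected points $X$. These cells have total measure at least $1/Z$.

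This proves Proposition \ref{prop_gowers}. In turn we obtain Proposition \ref{prop_moment}, Theorem \ref{thm_inverse}, Theorem \ref{thm_list}, and Theorem \ref{thm_main}.

\section{Failure for smooth hypersurfaces}\label{sec_smooth}

We now prove Theorem \ref{thm_smooth}. The quadratic symmetry mentioned in the introduction reduces the problem to an oscillatory integral with a flat phase. The unboundedness of such integrals goes back to Nagel and Wainger \cite{NW76}; see also \cite{ZZ26}. We give a direct construction.

Choose radii $1/4\geq R_1>r_1>R_2>r_2>\cdots$ with $R_{j+1}\leq r_j/4$ and $\log(R_j/r_j)\geq j\log(1/R_j)$. Let $0\leq\psi_j\leq1$ be smooth, equal to $1$ for $r_j\leq|y|\leq R_j$, and supported in $r_j/2<|y|<2R_j$. Put
\[
h(y)=\sum_{j\geq1}c_j\psi_j(y)\frac{y_1}{|y|}.
\]
Given $\ep>0$, choose the $c_j>0$ successively so small that the $j$-th term has $C^{j+1}$ norm at most $2^{-j}\ep$, and that $c_i\leq c_jr_i$ for $i>j$. Then $h$ is smooth, vanishes to infinite order at the origin, and has $C^2$ norm at most $\ep$.

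Let $\lam=1/c_j$, and consider
\[
I_j=\mathrm{p.v.}\int_{|y|<1}e^{-i\lam h(y)}\frac{y_1}{|y|^{n+1}}\,dy.
\]
For $|y|\leq r_j/2$ we have $|\lam h(y)|\leq2|y|$. So the region $|y|<r_j$ contributes $O(1)$. The region $|y|>R_j$ contributes $O(\log(1/R_j))$. The annulus $r_j\leq|y|\leq R_j$ contributes
\[
-i\log(R_j/r_j)\int_{S^{n-1}}\theta_1\sin\theta_1\,d\theta,
\]
and the last integral is positive. Hence $|I_j|\to\infty$.

Write $x=(x',x_{n+1})$, and let $Q$ also denote the symmetric matrix of the form. Let $\varphi$ be a fixed bump function equal to $1$ on a large ball, and put $f(x)=\varphi(x)e^{i\lam(x_{n+1}+Q(x'))}$. For $|x|\leq1$ and $|y|\leq1$,
\[
f(x-\ga(y))=f(x)\,e^{-i\lam h(y)}e^{-2i\lam(Qx')\cdot y}.
\]
Taking $\xi=2\lam Qx'$ shows that the operator in Theorem \ref{thm_smooth}, applied to $f$, is at least $|I_j|$ on the unit ball. Since $\|f\|_p$ does not depend on $j$, the theorem follows.

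\end{document}
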